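\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}^{N-1}}
\newcommand{\er}{\eqref}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Asymptotic behavior of critical points of the $H^{1/2}$ phase transition energy and integrality of the limit interface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u_\e$ be solutions of the half-Laplacian Allen--Cahn equation in an open set $\Omega\subset\R^N$, $N\geq2$, with energy $O(|\ln\e|)$. Without assuming minimality or stability, we show that along a subsequence
\[
\lim_{\e\to0^+}\frac1{|\ln\e|}\|u_\e\|^2_{H^{1/2}(\Omega')}=8D_N\int_{\Sigma\cap\Omega'}\theta\,d\HH,
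\]
where $(\Sigma,\theta)$ is a stationary rectifiable varifold and the multiplicity $\theta$ is an \emph{integer}. Here $D_N$ is a dimensional constant and $\Omega'\Subset\Omega$ is any open set with $\HH(\Sigma\cap\partial\Omega')=0$. This is the analogue of the Hutchinson--Tonegawa theorem for the half-Laplacian. The proof builds on Poliakovsky's method of differentiating the $H^{1/2}$ energy with respect to the scale.
\end{abstract}

\section{Introduction}

The Gagliardo seminorm
\[
\|u\|^2_{H^{1/2}(\Omega)}:=\int_\Omega\int_\Omega\frac{|u(x)-u(x')|^2}{|x-x'|^{N+1}}\,dx'dx
\]
diverges logarithmically when a jump is smoothed out at a small scale. Figalli and Jerison \cite{FJ} showed that, for a characteristic function, the coefficient of the logarithm is comparable to the perimeter. Hern\'andez \cite{He} computed the coefficient for Gaussian mollifications of bounded $BV$ functions, and Poliakovsky \cite{Po} treated general kernels, domains and exponents. In the quadratic case his result is the following.

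\begin{theorem}[\cite{Po}]\label{thmP}
Let $u\in BV(\R^N)\cap L^\infty$, let $\Omega$ be open with $|Du|(\partial\Omega)=0$, and let $\eta\in W^{1,1}(\R^N)$ have integral one. Put $\eta_\e=\e^{-N}\eta(\cdot/\e)$ and $D_N=\int_{\R^{N-1}}(1+|v|^2)^{-(N+1)/2}dv$. Then
\[
\lim_{\e\to0^+}\frac1{|\ln\e|}\|\eta_\e*u\|^2_{H^{1/2}(\Omega)}=2D_N\int_{J_u\cap\Omega}|u^+-u^-|^2\,d\HH .
\]
\end{theorem}

Consider now the phase transition energy
\[
\mathcal E_\e(u):=\frac{\gamma_N}{4}\|u\|^2_{H^{1/2}(\Omega)}+\frac1\e\int_\Omega W(u)\,dx .
\]
Here $\gamma_N=1/(\pi D_N)$ is the constant in the kernel $\gamma_N|x|^{-N-1}$ of $(-\Delta)^{1/2}$, and the double-well potential $W\in C^3([-1,1])$ satisfies
\begin{equation}\label{W}
W>0\ \text{ in }(-1,1),\qquad W(\pm1)=W'(\pm1)=0,\qquad W''(\pm1)>0 .
\end{equation}
By Theorem \ref{thmP}, a mollified interface between $-1$ and $1$ costs $\frac2\pi|\ln\e|$ per unit area, to leading order. The corresponding $\Gamma$-convergence theorems are due to Alberti, Bouchitt\'e and Seppecher \cite{ABS1,ABS2} and to Savin and Valdinoci \cite{SV}. They determine the limits of minimizers. They do not determine the limits of general solutions of
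\begin{equation}\label{AC}
(-\Delta)^{1/2}u+\frac1\e W'(u)=0\quad\text{in }\Omega .
\end{equation}

For the classical Allen--Cahn equation, Hutchinson and Tonegawa \cite{HT} proved that the energy of arbitrary solutions, when bounded, concentrates on a stationary integral varifold. For $(-\Delta)^s$ with $s<1/2$, Millot, Sire and Wang \cite{MSW} proved convergence to stationary nonlocal minimal surfaces. At the critical exponent $s=1/2$ there are results on layer solutions \cite{CSM}, on stable solutions \cite{FS}, and on boundary reactions in planar domains, where the interfaces are points \cite{Ku,CCK}. To our knowledge, the analogue of the Hutchinson--Tonegawa theorem for \er{AC} has remained open in every dimension $N\geq2$.

The main difficulty is integrality. The energy is spread over all scales between $\e$ and $1$. Two opposite interfaces at distance $\e^\alpha$ therefore cost $2(1-\alpha)$ times as much as a single one, and the scaling alone allows non-integer multiplicities. For the complex Ginzburg--Landau equation, which has the same scaling, such multiplicities do occur. Using the helical solutions of \cite{DDMR}, Pigati and Stern \cite{PS} showed that every value in $\{1\}\cup[2,\infty)$ is attained. Moreover, the proof in \cite{HT} rests on a pointwise gradient bound of Modica type, and we know of no such bound for \er{AC} when $N\geq2$.

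We prove that integrality nevertheless holds for \er{AC}. The result covers
\begin{itemize}
\item all solutions with the natural energy bound, whether stable or not;
\item every dimension $N\geq2$ and arbitrary exterior data in $[-1,1]$;
\item every potential satisfying \er{W}, with no symmetry assumption.
\end{itemize}

\begin{theorem}\label{main}
Let $N\geq2$, let $\Omega\subset\R^N$ be open, and let $\e_k\to0^+$. Let $u_k:\R^N\to[-1,1]$ be distributional solutions of \er{AC} with $\e=\e_k$, such that $\mathcal E_{\e_k}(u_k)\leq C|\ln\e_k|$. Then there are a relatively closed, countably $\HH$-rectifiable set $\Sigma\subset\Omega$, a locally $\HH$-integrable function $\theta:\Sigma\to\{1,2,3,\dots\}$, and $u\in BV_{loc}(\Omega,\{-1,1\})$, such that the following hold along a subsequence.
\begin{itemize}
\item[(i)] In the sense of Radon measures in $\Omega$,
\[
\mu_k:=\frac1{|\ln\e_k|}\bigg(\frac{\gamma_N}4\int_\Omega\frac{|u_k(x)-u_k(x')|^2}{|x-x'|^{N+1}}dx'+\frac{W(u_k(x))}{\e_k}\bigg)dx\ \rightharpoonup\ \frac2\pi\,\theta\,\HH\llcorner\Sigma .
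\]
\item[(ii)] The varifold $(\Sigma,\theta)$ is stationary: $\int_\Sigma\theta\Div_\Sigma\xi\,d\HH=0$ for all $\xi\in C^1_c(\Omega,\R^N)$.
\item[(iii)] $u_k\to u$ in $L^1_{loc}(\Omega)$ and locally uniformly in $\Omega\setminus\Sigma$. The multiplicity $\theta$ is odd $\HH$-a.e.\ on $J_u$ and even $\HH$-a.e.\ on $\Sigma\setminus J_u$.
\end{itemize}
Moreover, for every open $\Omega'\Subset\Omega$ with $\HH(\Sigma\cap\partial\Omega')=0$,
\begin{equation}\label{formula}
\lim_{k\to\infty}\frac1{|\ln\e_k|}\|u_k\|^2_{H^{1/2}(\Omega')}=8D_N\int_{\Sigma\cap\Omega'}\theta\,d\HH .
\end{equation}
\end{theorem}

We deduce this from a local theorem on boundary reactions. Write $y=(x,t)\in\R^N\times\R$ and identify $x$ with $(x,0)$. Let $O\subset\R^{N+1}$ be open, and put $O^+=O\cap\{t>0\}$ and $\Omega=O\cap\{t=0\}$. By a \emph{solution in $O$} we mean a function $U\in C^2(O^+\cup\Omega)$, with trace $u$ on $\Omega$, such that
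\begin{equation}\label{BR}
|U|\leq1,\qquad\Delta U=0\ \text{ in }O^+,\qquad\partial_tU=\frac1\e W'(u)\ \text{ on }\Omega .
\end{equation}
Its potential and total energy measures are
\[
\nu:=\frac{W(u)}{\e}\,\mathcal L^N\llcorner\Omega,\qquad E:=\frac12|\nabla U|^2\,\mathcal L^{N+1}\llcorner O^++\nu .
\]

\begin{theorem}\label{mainBR}
Let $N\geq2$, and let $U_k$ be solutions in $O$ with $\e=\e_k\to0^+$. Assume that the measures $E_k/|\ln\e_k|$ are locally bounded in $O$. Then the measures $\nu_k$ are locally bounded. Along a subsequence,
\[
\frac{E_k}{|\ln\e_k|}\rightharpoonup\frac2\pi\,\theta\,\HH\llcorner\Sigma\quad\text{in }O,
\]
where $\Sigma$, $\theta$ and $u$ are as in Theorem \ref{main} and satisfy (ii) and (iii).
\end{theorem}

The idea of \cite{Po} is to differentiate the energy with respect to the scale. This turns the logarithmic limit into a quantity at a single scale, which is evaluated by blowing up at the jump points. We apply this to solutions. Along most lines normal to the limit interface, the derivative of the energy with respect to $\ln r$ counts, on average, the number $n(r)$ of jumps visible at resolution $r$. In contrast with \cite{Po}, this number could depend on $r$, because opposite jumps cancel. Cancellation can only make it decrease as $r$ grows.

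The new step is the reverse inequality. A Pohozaev inequality at a small scale $s$ shows that each visible jump carries a definite amount of potential energy plus tangential Dirichlet energy. The monotonicity formula at a large scale $r$, averaged over its centers, bounds the same quantity in terms of $n(r)$. The two constants agree, so $n(r)=n(s)$ on most lines, and this integer is the multiplicity.

Several other steps follow known schemes. The lower energy bound and the bound on the potential are modeled on the Ginzburg--Landau theory of Lin and Rivi\`ere \cite{LR} and of Bethuel, Brezis and Orlandi \cite{BBO}. The rectifiability argument is that of Ambrosio and Soner \cite{AS}. The reduction to typical slices goes back to Allard \cite{Al1,Al2} and Lin \cite{Li}, and it was used at the logarithmic scaling in \cite{PS}. Lemma \ref{poh} is a relative of the Pohozaev identity for vortices in \cite{BBH}. We treat only flat boundaries, and we do not identify the limit of the measures $\nu_k$ themselves.

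Section \ref{proofs} contains the proofs of Theorems \ref{main} and \ref{mainBR}. The known results that we use are stated in the Appendix.

\section{Proof of the main results}\label{proofs}

We denote by $B_r(y)$ an open ball in $\R^{N+1}$ and by $B_r^+(y)$ its part in $\{t>0\}$. Integrals in $dy$ are taken over $\{t>0\}$. We put $L=|\ln\e|$. Unless stated otherwise, constants depend only on $N$ and $W$. Fix $\beta\in(0,1)$ and $\kappa>0$ such that $W''(b)\geq\kappa$ for $\beta\leq|b|\leq1$, and define the transition set
\[
Z:=\{x\in\Omega:\ |u(x)|\leq\beta\}.
\]
If $U$ is a solution, then $U(x_0+r\,\cdot)$ is a solution with parameter $\e/r$ and energy measure $r^{1-N}E(x_0+r\,\cdot)$.

Let $X\in C_c^1(O,\R^{N+1})$ be tangent to $\{t=0\}$. Testing \er{BR} with $X\cdot\nabla U$ gives
\begin{equation}\label{stat}
\int\Big(\frac12|\nabla U|^2\Div X-\nabla U\cdot(DX)\nabla U\Big)dy+\int\Div_xX\,d\nu=0 .
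\end{equation}
Fix a radial, radially nonincreasing $\phi\in C_c^\infty(B_1(0))$ with $\phi=1$ on $B_{1/2}(0)$. Define the smooth function $\omega\geq0$ by $\nabla\phi(y)=-\omega(y)y$. For $x\in\Omega$ put
\[
\Theta(x,r):=r^{1-N}\int\phi\Big(\frac{y-x}r\Big)dE(y),\qquad g(x,r):=r\,\partial_r\Theta(x,r).
\]
The choice $X=(y-x)\phi((y-x)/r)$ in \er{stat} yields the well-known monotonicity formula (cf.\ \cite{CC}):
\begin{equation}\label{mono}
g(x,r)=r^{1-N}\int\phi\Big(\frac{y-x}r\Big)d\nu+r^{1-N}\int\omega\Big(\frac{y-x}r\Big)\Big(\frac{y-x}r\cdot\nabla U\Big)^2dy\geq0 .
\end{equation}
In particular,
\begin{equation}\label{nug}
\nu(B_{r/2}(x))\leq r^{N-1}g(x,r).
\end{equation}

\begin{lemma}\label{point}
Let $y=(x,t)$ with $t\geq0$, let $R\geq\e$, and let $B_R(y)\subset O$. Then $|\nabla U(y)|\leq C/\e$. If moreover $B_R(y)\cap Z=\emptyset$, then $|\nabla U(y)|\leq C/R$. If in addition $t=0$, then $1-|u(x)|\leq C\e/R$, and hence $W(u(x))/\e\leq C\e/R^2$.
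\end{lemma}

\begin{proof}
The first bound follows from Theorem \ref{reg}(a) and the interior estimates for harmonic functions. For the others we may assume that $R\geq100\e$ and $t<R/8$. We may also assume that $u>\beta$ on $B_R(y)\cap\Omega$, the case $u<-\beta$ being similar. Then $h=1-U$ satisfies $0\leq h\leq2$, and $-\partial_th+\kappa h/\e\leq0$ on the flat boundary.

Let $|x_0-x|\leq R/4$ and $\varrho=R/2$. The function
\[
H(x',t')=2(N+1)\frac{t'+\e/\kappa}{\varrho}+2\,\frac{|x'-x_0|^2-Nt'^2}{\varrho^2}
\]
is harmonic. It is at least $2$ on the curved boundary of $B_\varrho^+(x_0)$, and $-\partial_tH+\kappa H/\e\geq0$ on the flat boundary. By the maximum principle $h\leq H$. Thus
\[
h(x_0,t')\leq C(t'+\e)/R\qquad\text{for }0\leq t'<R/2 .
\]
This gives the bound on $1-|u|$. If $t\geq\e/2$, the gradient bound follows from the interior estimate in $B_t(y)$. If $t<\e/2$, apply Theorem \ref{reg}(b) in $B_\e^+(x)$. There $\e\,\partial_th=h\int_0^1W''(1-\tau h)\,d\tau$ on the flat boundary, and the coefficient is uniformly Lipschitz after rescaling by $\e$.
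\end{proof}

The next lemma uses the formula of \cite{Po} for the derivative of a mollification with respect to its scale.

\begin{lemma}\label{cacc}
Let $x\in\Omega$, $r\geq\e$ and $B_{12r}(x)\subset O$. Put $q=r^{1-N}\nu(B_{2r}(x))$. Then
\begin{align}
\Theta(x,r)&\leq Cq\big(1+\ln(r/\e)\big)+C,\label{c1}\\
\Theta(x,r)&\leq Cq\big(1+\Theta(x,12r)\big)+Cg(x,r)^{1/2}.\label{c2}
\end{align}
\end{lemma}

\begin{proof}
Let $v=\max\{-1,\min\{1,u/\beta\}\}$. By Lemma \ref{point} and \er{W},
\begin{equation}\label{v}
|\nabla v|\leq C\frac{W(u)}\e,\qquad|u-v|^2+|W'(u)(u-v)|\leq CW(u).
\end{equation}
Let $\eta\geq0$ be a smooth kernel of integral one supported in the unit ball of $\R^N$, and put $V(\xi,t)=\int\eta(\zeta)v(\xi+t\zeta)\,d\zeta$. Then $|V|\leq1$, and
\[
\partial_tV(\xi,t)=\int\eta(\zeta)\,\zeta\cdot\nabla v(\xi+t\zeta)\,d\zeta .
\]
Hence $|\nabla V(\xi,t)|\leq Ct^{-N}\nu(B_t(\xi))$ in $B_r^+(x)$. Also $|\nabla V|\leq C/(t+\e)$, since $|v|\leq1$ and $|\nabla v|\leq C/\e$.

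Using each of these two bounds once, we obtain
\[
\int_{B_r^+(x)}|\nabla V|^2dy\leq C\nu(B_{2r}(x))\big(1+\ln(r/\e)\big).
\]
Using the first bound twice, and then \er{nug}, we obtain
\begin{align*}
\int_{B_r^+(x)}|\nabla V|^2dy&\leq C\int_{B_{2r}(x)}\int_0^r t^{-N}\nu(B_{2t}(x'))\,dt\,d\nu(x')\\
&\leq C\int_{B_{2r}(x)}\Theta(x',4r)\,d\nu(x')\leq C\nu(B_{2r}(x))\,\Theta(x,12r).
\end{align*}

Now put $\tilde\phi=\phi((\cdot-x)/r)$ and test \er{BR} with $\tilde\phi\,(U-V)$. By \er{v} and Young's inequality,
\[
\frac12\int\tilde\phi|\nabla U|^2dy\leq\frac12\int\tilde\phi|\nabla V|^2dy+C\nu(B_r(x))+2\int|\nabla\tilde\phi\cdot\nabla U|\,dy .
\]
By \er{mono} and the Cauchy--Schwarz inequality, the last term is at most $Cr^{N-1}g(x,r)^{1/2}$. This gives \er{c2}. Since $|\nabla\phi|^2\leq C\phi$, the same term is also at most $\frac14\int\tilde\phi|\nabla U|^2dy+Cr^{N-1}$. This gives \er{c1}.
\end{proof}

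\begin{lemma}\label{eta}
There is $c_1>0$ such that $\Theta(x,r)\geq c_1\ln(r/\e)$ whenever $x\in Z$, $r\geq\e$ and $B_{2r}(x)\subset O$.
\end{lemma}

\begin{proof}
Since $|\nabla u|\leq C/\e$ near $x$, we have $\Theta(x,\e)\geq c>0$. It therefore suffices to bound
\[
I:=\Theta(x,16\varrho)-\Theta(x,\varrho)=\int_\varrho^{16\varrho}g(x,\tau)\frac{d\tau}\tau
\]
from below by a positive constant, for $\e\leq\varrho\leq r/16$. By \er{nug} we have $\nu(B_{4\varrho}(x))\leq CI\varrho^{N-1}$. There is also $\varrho'\in[\varrho,4\varrho/3]$ with $g(x,\varrho')\leq CI$. Applying \er{c2} at the scale $\varrho'$ gives
\[
\Theta(x,\varrho)\leq CI\big(1+\Theta(x,\varrho)+I\big)+CI^{1/2}.
\]
If $I$ is small, it follows that $c\leq\Theta(x,\varrho)\leq CI^{1/2}$. Hence $I$ is bounded below.
\end{proof}

\begin{lemma}\label{pot}
Let $x_0\in\Omega$, $B_4(x_0)\subset O$, and $E(B_4(x_0))\leq A_0L$ with $A_0\geq1$. If $\e$ is small enough, then $\nu(B_1(x_0))\leq CA_0^2$.
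\end{lemma}

\begin{proof}
Let $x\in Z\cap B_2(x_0)$. Since $\int_0^1g(x,r)\,dr/r\leq A_0L$, there is $r_x\in[\e^{1/2},1/12]$ with $g(x,12r_x)\leq CA_0$. By \er{nug} and Lemma \ref{eta},
\[
\nu(B_{6r_x}(x))\leq CA_0r_x^{N-1}\leq\frac{CA_0}{L}E(B_{r_x}(x)).
\]
Choose disjoint balls $B_{r_i}(x_i)$ from this family such that the balls $B_{5r_i}(x_i)$ cover $Z\cap B_2(x_0)$. The union of the balls $B_{6r_i}(x_i)$ then has $\nu$-measure at most $CA_0^2$. The remaining points of $B_1(x_0)\cap\Omega$ are at distance at least $\e^{1/2}$ from $Z$. At these points $W(u)/\e\leq C$, by Lemma \ref{point}.
\end{proof}

From now on we also write $y=(z,w)$, with $z\in\R^{N-1}$ and $w=(x_N,t)$. A real number $a$ is identified with $w=(a,0)$. Balls in $\R^{N-1}$ are denoted by $B'_r(z)$, and $B_r'=B_r'(0)$. Put
\[
\Phi_0(w):=\int_{\R^{N-1}}\phi(z,w)\,dz,\qquad c_\phi:=\Phi_0(0)=\max\Phi_0 .
\]
Since $\nabla\phi=-\omega y$, we have
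\begin{equation}\label{ker}
\int_{\R^{N-1}}\omega(z,w)\,z\otimes z\,dz=\Phi_0(w)I_{N-1},\qquad\int_{\R^{N-1}}\int_0^1\omega(z,\rho,0)\,\rho\,d\rho\,dz=c_\phi .
\end{equation}

\begin{lemma}\label{poh}
Let $x\in\Omega$ and $B_1(x)\subset O$. Let $P\subset\R^N$ be a linear hyperplane with unit normal $e_P$, and let $\Pi$ be the orthogonal projection of $\R^{N+1}$ onto $P$. Put $\phi_x=\phi(\cdot-x)$ and $\omega_x=\omega(\cdot-x)$. Then
\begin{multline}\label{poheq}
g(x,1)+\int\phi_x\,d\nu+\int\Big(2\phi_x|\Pi\nabla U|^2-\omega_x\big((y-x)\cdot\Pi\nabla U\big)^2\Big)dy\\
\geq\frac1\pi\int_P\int_0^1\omega(\xi+\rho e_P)\big|u(x+\xi+\rho e_P)-u(x+\xi-\rho e_P)\big|^2\rho\,d\rho\,d\HH(\xi).
\end{multline}
\end{lemma}

\begin{proof}
We may assume that $x=0$ and $P=\{x_N=0\}$. Let $(\rho,\alpha)$ be the polar coordinates of $w$, with $0\leq\alpha\leq\pi$. Put $a=w\cdot\nabla_wU$ and $b=z\cdot\nabla_zU$. Taking $X=(0,w)\phi$ in \er{stat} gives
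\[
\int\phi|\nabla_zU|^2dy+\int\phi\,d\nu=\int\omega\Big(\frac{\rho^2}2|\nabla U|^2-a(a+b)\Big)dy+\int\omega\,x_N^2\,d\nu .
\]
We have $\rho^2|\nabla U|^2\geq a^2+(\partial_\alpha U)^2$ and $a^2-2a(a+b)=b^2-(a+b)^2$. Therefore
\[
2\int\phi|\nabla_zU|^2dy+2\int\phi\,d\nu\geq\int\omega\big((\partial_\alpha U)^2+b^2-(a+b)^2\big)dy .
\]
By \er{mono}, $g(0,1)=\int\phi\,d\nu+\int\omega(a+b)^2dy$. So the left side of \er{poheq} is at least $\int\omega(\partial_\alpha U)^2dy$. Finally,
\[
\int_0^\pi(\partial_\alpha U)^2d\alpha\geq\frac1\pi|u(z,\rho)-u(z,-\rho)|^2,
\]
and $\omega$ does not depend on $\alpha$.
\end{proof}

The central step is the case of a flat limit.

\begin{proposition}\label{flat}
Let $U_k$ be solutions in $B_{10}(0)$ with $\e_k\to0^+$, and let $L_k=|\ln\e_k|$. Assume that, for some constant $\theta>0$,
\[
\frac{E_k}{L_k}\rightharpoonup\frac2\pi\,\theta\,\HH\llcorner\{w=0\}\ \text{ in }B_{10}(0),\qquad\int_{B_9^+(0)}|\nabla_zU_k|^2dy=o(L_k).
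\]
Assume also that $u_k$ converges in $L^1_{loc}$ to a constant $u^\pm\in\{-1,1\}$ on $B_{10}(0)\cap\{t=0,\ \pm x_N>0\}$. Then $\theta$ is an integer, and it is odd if and only if $u^+\neq u^-$.
\end{proposition}

\begin{proof}
We omit the index $k$ and always take $k$ large. Fix $\delta\in(0,1/8)$ and put $s_0=\e^{1-\delta}$. Constants $C$ may depend on $\theta$, but not on $\delta$. The symbol $o(\cdot)$ refers to $k\to\infty$ with $\delta$ and the parameters $\lambda$, $K$ below fixed. It is uniform in the points and scales under consideration.

By \er{mono} and Lemma \ref{pot},
\begin{equation}\label{apriori}
\Theta(x,r)\leq CL\quad(|x|\leq6,\ r\leq2),\qquad\nu(B_4(0))\leq C .
\end{equation}
We write $Z$ for $Z\cap B_8(0)$. By Lemma \ref{eta}, $|x_N|=o(1)$ on $Z$.

\medskip\noindent\emph{Step 1. Good slices.}
Let $\psi(w)=\phi(0,w)$, and let $f$ be the density of the projection of $\psi E/L$ onto the $z$ variable. Take $X=(\psi(w)\xi(z),0)$ in \er{stat}, with $\xi\in C^1_c(B_6',\R^{N-1})$. We obtain
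\[
\int f\Div\xi\,dz=\frac1L\int\Big(\psi\,\nabla_zU\cdot(D\xi)\nabla_zU+(\xi\cdot\nabla_zU)(\nabla\psi\cdot\nabla_wU)\Big)dy .
\]
The hypotheses and the Cauchy--Schwarz inequality show that Lemma \ref{const} applies. Hence $f\to\frac2\pi\theta$ in $L^1(B_3')$, and
\[
h(z):=\Big|f(z)-\frac2\pi\theta\Big|+\frac1L\int_{\{|w|<1,\ t>0\}}|\nabla_zU|^2dw
\]
tends to zero in $L^1(B_3')$.

Partition $\R^{N-1}$ into congruent cubes of diameter $s_0$, called cells. Let $G$ be the set of $z\in B_1'$ whose cell contains a point of $B_1'$ where the maximal function of $h\chi_{B_3'}$ is at most $\|h\|_{L^1(B_3')}^{1/2}$. The maximal theorem gives
\begin{equation}\label{good}
|B_1'\setminus G|=o(1),\qquad\varrho^{1-N}\int_{B'_\varrho(z)}h\,dz'=o(1)\quad(z\in G,\ s_0\leq\varrho\leq1).
\end{equation}

\medskip\noindent\emph{Step 2. The transition set near a good slice.}
We claim that there is $\tau=o(1)$ with the following property. If $z\in G$, $(z',a)\in Z$ and $\varrho:=|z'-z|\in[s_0,1/4]$, then some $(z'',a')\in Z$ satisfies
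\[
|z''-z|+|a'-a|\leq\tau\varrho .
\]
Suppose that this fails along a subsequence for a fixed $\tau>0$. Rescale by $\varrho$ about $(z,a)$ and divide the energy by $L$. By \er{apriori}, a subsequence of these measures converges in $B_3(0)$ to a measure $\bar\mu$. Use \er{stat} with $X=\zeta e_j$, where $j\leq N-1$. The bound on $\nabla_zU$ in \er{good} gives $\partial_j\bar\mu=0$.

We may assume that the rescaled points $(z',a)$ converge to a point $(\xi,0)$ with $|\xi|=1$. Since $\ln(\varrho/\e)\geq\delta L$, Lemma \ref{eta} shows that $(\xi,0)\in\supp\bar\mu$. By translation invariance, $0\in\supp\bar\mu$. But $B_{\tau\varrho/2}(z,a)$ misses $Z$, so $\bar\mu$ vanishes near $0$ by Lemma \ref{point}. This proves the claim.

For $z\in G$, let $z^*$ be the center of its cell. Choose a maximal $s_0$-separated subset $F(z)$ of
\[
\{a\in\R:\ (z',a)\in Z\text{ for some }z'\in B'_{2s_0}(z^*)\},
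\]
depending only on the cell. The corresponding points of $Z$ are centers of disjoint balls of radius $s_0/2$. By Lemma \ref{eta}, each ball has energy at least $c\,\delta Ls_0^{N-1}$. By \er{good}, their total energy is at most $CLs_0^{N-1}$. Hence
\[
\#F(z)\leq m:=C/\delta .
\]
Iterating the claim until the horizontal distance from $z$ drops below $s_0$ gives
\begin{equation}\label{cone}
\dist(a,F(z))\leq s_0+2\tau|z'-z|\qquad\text{if }z\in G,\ (z',a)\in Z,\ |z'-z|\leq\tfrac14 .
\end{equation}
In particular $F(z)\neq\emptyset$, because $\theta>0$. It also follows that
\begin{equation}\label{near}
\dist(a,F(z))\leq2s_0+2\tau|z'-z|\qquad\text{if }z,z'\in G,\ a\in F(z'),\ |z'-z|\leq\tfrac18 .
\end{equation}

\medskip\noindent\emph{Step 3. Counting jumps.}
Call a scale $\varrho$ \emph{regular} for $z\in G$ if $Ls_0\leq\varrho\leq1/L$ and no distance between two points of $F(z)$ lies in $[\varrho/L,L\varrho]$. The regular scales form at most $m^2$ intervals. The other scales in $[s_0,1]$ have measure $O(m^2\ln L)=o(L)$ with respect to $d\varrho/\varrho$.

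At a regular scale, $F(z)$ splits into \emph{clusters} of diameter less than $\varrho/L$, at mutual distances greater than $L\varrho$. The clusters do not change within an interval of regular scales. Let $F_\varrho(z)$ consist of the smallest element of each cluster. We call $a\in F_\varrho(z)$ \emph{odd} if $u(z,a+\varrho)$ and $u(z,a-\varrho)$ have opposite signs, and \emph{even} otherwise. Let $n(z,\varrho)$ be the number of odd elements. If $\varrho$ is not regular for $z$, put $n(z,\varrho)=0$.

By \er{cone}, $u(z,\cdot)$ can change sign in $[-1,1]$ only within distance $s_0$ of $F(z)$. A cluster at a larger regular scale is a union of clusters at a smaller one, and the parities add. Thus, on regular scales,
\begin{equation}\label{parity}
n(z,\cdot)\text{ is nonincreasing, and }n(z,\varrho)\text{ is odd if and only if }u^+\neq u^- .
\end{equation}

Consider any sequence of points $z\in G$, regular scales $\varrho$ and elements $a\in F_\varrho(z)$. Rescale $U$ by $\varrho$ about $(z,a)$. By \er{cone}, on each bounded set the rescaled transition set lies in $\{|x_N|=o(1)\}$. By Lemma \ref{point}, the rescaled functions are locally uniformly Lipschitz in $\{t\geq0,\ w\neq0\}$. Every limit is a bounded harmonic function in $\{t>0\}$ whose boundary value on each of the half-spaces $\{\pm x_N>0\}$ is $1$ or $-1$. Such a function is the Poisson integral of its boundary values. Denoting the polar angle of $w$ by $\alpha$, we conclude that along subsequences
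\begin{equation}\label{profile}
U\big((z,a)+\varrho y\big)\to
\begin{cases}\pm\big(1-\frac2\pi\alpha\big)&\text{if $a$ is odd},\\ \pm1&\text{if $a$ is even}.\end{cases}
\end{equation}
The convergence is locally uniform in $\{t\geq0,\ w\neq0\}$, and it holds in $C^1_{loc}(\{t>0\})$.

\medskip\noindent\emph{Step 4. The energy as an integral over scales.}
We show that, for $z\in G$ and $r$ regular for $z$,
\begin{equation}\label{Xi}
\Xi(z,r):=\sum_{a\in F_r(z)}\Theta((z,a),r)=\frac2\pi c_\phi\bigg(\theta L-\int_r^1n(z,\varrho)\frac{d\varrho}\varrho\bigg)+o(L).
\end{equation}
By \er{good},
\begin{equation}\label{cyl}
r^{1-N}\int\phi\Big(\frac{z'-z}r,0\Big)\psi(w)\,dE(z',w)=\frac2\pi c_\phi\theta L+o(L).
\end{equation}
Put $d(w)=\dist(w,F(z))$ and fix $\lambda\in(0,1)$. We split the integral according to the size of $d(w)$.

Suppose first that $|z'-z|\leq r$, $|w|\leq1$ and $d(w)\geq\lambda r$. By \er{cone}, the point $(z',w)$ is at distance at least $d(w)/8$ from $Z$. Lemma \ref{point} gives $|\nabla U|\leq C/d(w)$, and $W(u)/\e\leq C\e/d(w)^2$ when $t=0$. So the potential contributes $o(1)$ to \er{cyl} in this region. For $\varrho\geq\lambda r$ put
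\[
I(z',\varrho):=\frac12\int_{\{\varrho<d(w)\leq2\varrho,\ t>0\}}\psi(w)|\nabla U(z',w)|^2dw\leq Cm .
\]
If $\varrho\geq r$ is regular, then \er{profile} and dominated convergence give
\[
I(z',\varrho)=\frac{2\ln2}\pi\,n(z,\varrho)+o(1).
\]
The function $(\ln2)^{-1}\int_r^1\chi_{\{\varrho<d\leq2\varrho\}}\,d\varrho/\varrho$ takes values in $[0,1]$. It equals one where $2r\leq d\leq1$ and vanishes where $d\leq r$. The regions $\{\lambda r\leq d\leq2r\}$ and $\{d\geq1\}$ contribute only $O(m\ln(2/\lambda))$. Hence the contribution of $\{d\geq\lambda r\}$ to \er{cyl} is
\[
\frac2\pi c_\phi\int_r^1n(z,\varrho)\frac{d\varrho}\varrho+o(L).
\]
Its contribution to $\Xi(z,r)$ is $O(m\ln(2/\lambda))=o(L)$.

On $\{d<\lambda r\}$, the weight in \er{cyl} differs by at most $C\lambda$ from
\[
\sum_{a\in F_r(z)}\phi\big((y-(z,a))/r\big).
\]
Both weights vanish for $|z'-z|\geq r$. By \er{good}, the two integrals over this region differ by at most $C\lambda L$ after multiplication by $r^{1-N}$. Since $\lambda$ is arbitrary, \er{Xi} follows.

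\medskip\noindent\emph{Step 5. Choice of two scales.}
For regular $\varrho$ put
\[
\Lambda(z,\varrho):=\sum_{a\in F_\varrho(z)}g((z,a),\varrho)=\varrho\,\partial_\varrho\Xi(z,\varrho),
\]
and put $\Lambda(z,\varrho)=0$ otherwise. Apply \er{Xi} on each of the at most $m^2$ intervals of regular scales. For every interval $\mathcal I\subset[s_0,1]$ and every $z\in G$ we get
\begin{equation}\label{rate}
\int_{\mathcal I}\Big(\Lambda(z,\varrho)-\frac2\pi c_\phi\,n(z,\varrho)\Big)\frac{d\varrho}\varrho=o(L).
\end{equation}
Let $G_\varrho$ be the set of $z\in G$ for which $\varrho$ is regular. By Fubini's theorem, $|B_1'\setminus G_\varrho|=o(1)$ for all $\varrho\in[s_0,1]$ outside a set of $d\varrho/\varrho$-measure $o(L)$. The integrand in \er{rate} is at least $-Cm$, so the inequality $\leq o(L)$ survives the removal of these scales. Integrating it over $z\in G$, we find
\[
s\in[\e^{1-\delta},\e^{1-2\delta}],\qquad r\in[\e^{2\delta},\e^\delta]
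\]
such that, for both $\varrho=s$ and $\varrho=r$,
\begin{equation}\label{two}
|B_1'\setminus G_\varrho|=o(1),\qquad\int_{G_\varrho}\Lambda(z,\varrho)\,dz\leq\frac2\pi c_\phi\int_{G_\varrho}n(z,\varrho)\,dz+o(1).
\end{equation}
Note that $s/r\leq\e^{1/2}$.

\medskip\noindent\emph{Step 6. Comparison of the two scales.}
We prove that
\begin{equation}\label{reverse}
\int_{G_s}n(z,s)\,dz\leq\int_{G_r}n(z,r)\,dz+o(1).
\end{equation}
Fix a large number $K$ and tile $\R^{N-1}$ by cubes $Q$ of side $Ks$. Put
\[
\sigma=\big(|B_1'\setminus G_s|+|B_1'\setminus G_r|+1/L\big)^{1/2}=o(1).
\]
Call $Q\subset B_1'$ \emph{admissible} if $|Q\setminus G_s|\leq\sigma|Q|$ and there is a point $z_Q\in Q\cap G_s$ with $|B_r'(z_Q)\setminus G_r|\leq\sigma r^{N-1}$. By Fubini's theorem and Chebyshev's inequality, the admissible cubes cover $B_1'$ up to measure $o(1)$. For admissible $Q$ and $a\in F_s(z_Q)$ put
\[
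x_{Q,a}=(z_Q,a),\qquad R_{Q,a}=Q\times\{|w-a|<2s\}.
\]
These boxes are pairwise disjoint.

\smallskip\emph{The large scale.} Write $Y=(y-(z,b))/r$, and define
\begin{align*}
\Phi(y)&=r^{1-N}\int_{G_r}\sum_{b\in F_r(z)}\phi(Y)\,dz,\\
M(y)&=r^{1-N}\int_{G_r}\sum_{b\in F_r(z)}\omega(Y)\,Y\otimes Y\,dz .
\end{align*}
Both are nonnegative and Lipschitz with constant $C/r$. By \er{mono},
\begin{equation}\label{avg}
\int_{G_r}\Lambda(z,r)\,dz=\int\Phi\,d\nu+\int\nabla U\cdot M\nabla U\,dy .
\end{equation}
Fix $(Q,a)$. By \er{near}, for each $z\in G_r\cap B_r'(z_Q)$ there is $b\in F_r(z)$ with $|b-a|=o(r)$. All other elements of $F_r(z)$ are at distance more than $r$ from $a$. Admissibility and \er{ker} now give
\[
\Phi(x_{Q,a})=c_\phi+o(1),\qquad M(x_{Q,a})=c_\phi\Pi_0+o(1),
\]
where $\Pi_0$ is the projection onto the $z$ variables.

The last row and column of $M(x_{Q,a})$ vanish, because $x_{Q,a}$ and all the centers $(z,b)$ lie in $\{t=0\}$. So the eigenvectors of its $N-1$ largest eigenvalues span a hyperplane $P=P_{Q,a}$ of $\R^N$. The projection $\Pi=\Pi_{Q,a}$ onto $P$ satisfies
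\[
\Pi=\Pi_0+o(1),\qquad M(x_{Q,a})\geq(c_\phi-o(1))\Pi .
\]
On $R_{Q,a}$ we therefore have $\Phi\geq c_\phi-o(1)$ and
\[
M\geq(c_\phi-o(1))\Pi-CK\e^{1/2}I_{N+1}.
\]
Define
\[
p_{Q,a}:=\nu(R_{Q,a})+\int_{R_{Q,a}}|\Pi_{Q,a}\nabla U|^2dy .
\]
The total energy of the boxes is at most $CL$, and $\e^{1/2}L\to0$. Thus \er{avg} gives
\begin{equation}\label{large}
(c_\phi-o(1))\sum_{Q,a}p_{Q,a}\leq\int_{G_r}\Lambda(z,r)\,dz+o(1).
\end{equation}

\smallskip\emph{The small scale.} Let $Q$ be admissible and $z\in Q\cap G_s$. Applying \er{near} in both directions, we get a bijection $a\mapsto a(z)$ from $F_s(z_Q)$ onto $F_s(z)$ with $|a(z)-a|=o(s)$. It preserves parity, by \er{profile}. In particular $n(z,s)=n(z_Q,s)$.

Fix an odd $a\in F_s(z_Q)$ and put $x(z)=(z,a(z))$. For the next computation, rescale so that $s=1$ and $x_{Q,a}=0$. Apply Lemma \ref{poh} at $x(z)$ with the hyperplane $P_{Q,a}$. By \er{profile}, \er{ker} and $\Pi=\Pi_0+o(1)$, the right side of \er{poheq} is $\frac4\pi c_\phi+o(1)$.

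Multiply this inequality by
\[
\chi(z)=\min\Big\{1,\ K^{-1/2}\big(\dist(z,\R^{N-1}\setminus Q)-1\big)^+\Big\}
\]
and integrate over $Q\cap G_s$. Note that $\int\chi\,dz\geq(1-CK^{-1/2})|Q|$. The resulting weights in the $y$ variable vanish outside $R_{Q,a}$.

To evaluate them, recall that $|\nabla\chi|\leq K^{-1/2}$, $a(z)=o(1)$ and $|Q\setminus G_s|=o(1)$. For $y=(z',w)$ and $Y=y-x(z)$, identity \er{ker} gives
\begin{align*}
\int_{Q\cap G_s}\chi(z)\phi(Y)\,dz&=\chi(z')\Phi_0(w)+O(K^{-1/2})+o(1),\\
\int_{Q\cap G_s}\chi(z)\omega(Y)\,\Pi Y\otimes\Pi Y\,dz&=\chi(z')\Phi_0(w)\,\Pi+O(K^{-1/2})+o(1).
\end{align*}
In the second line, both the integral and the main term vanish on $P^\perp$. Hence so does the error, and it lies between $\pm(CK^{-1/2}+o(1))\Pi$. The integrand coming from the last term on the left of \er{poheq} is therefore at most
\[
\big(2\chi\Phi_0-\chi\Phi_0+CK^{-1/2}+o(1)\big)|\Pi\nabla U|^2 .
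\]
Since $\chi\Phi_0\leq c_\phi$, we obtain, in the original variables,
\begin{multline}\label{small}
\big(c_\phi+CK^{-1/2}+o(1)\big)p_{Q,a}+\int_{Q\cap G_s}g(x(z),s)\,dz\\
\geq\big(1-CK^{-1/2}-o(1)\big)\frac4\pi c_\phi|Q| .
\end{multline}

Now sum \er{small} over all admissible $Q$ and all odd $a$, and use \er{large}. We have $n\leq m$, and by \er{two} the integrals of $\Lambda$ are at most $Cm$. Hence
\[
\int_{G_r}\Lambda(z,r)\,dz+\int_{G_s}\Lambda(z,s)\,dz\geq\frac4\pi c_\phi\int_{G_s}n(z,s)\,dz-CmK^{-1/2}-o(1).
\]
Together with \er{two}, this yields \er{reverse} up to an error $CmK^{-1/2}$. The scales $s$ and $r$ do not depend on $K$, so \er{reverse} follows by letting $K\to\infty$.

\medskip\noindent\emph{Step 7. Conclusion.}
On $G_s\cap G_r$, the difference $n(z,s)-n(z,r)$ is a nonnegative integer, by \er{parity}. By \er{reverse}, it vanishes outside a set of measure $o(1)$. By \er{apriori} and Chebyshev's inequality, we can therefore choose $z\in G_s\cap G_r$ with
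\[
n(z,s)=n(z,r)=:n_k,\qquad\nu\big(B_{2s}'(z)\times[-1,1]\big)\leq Cs^{N-1}.
\]
The balls $B_{2s}(z,a)$, $a\in F_s(z)$, are disjoint, and $\ln(s/\e)\leq2\delta L$. Summing \er{c1} over these balls gives
\[
0\leq\Xi(z,s)\leq C\delta L+Cm .
\]
For regular scales, $n(z,\varrho)=n_k$ when $\varrho\in[s,r]$ and $n(z,\varrho)\leq n_k$ when $\varrho\geq r$. Also $\ln(r/s)\geq(1-4\delta)L$. Thus \er{Xi} at the scale $s$ implies
\[
(1-4\delta)n_k-o(1)\leq\theta\leq n_k+C\delta+o(1).
\]
Hence $|\theta-n_k|\leq C\delta+o(1)$, with $C$ independent of $\delta$. By \er{parity}, the integer $n_k$ is odd exactly when $u^+\neq u^-$. Letting $\delta\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainBR}]
Put $L_k=|\ln\e_k|$. Lemma \ref{pot}, after a fixed rescaling, shows that the measures $\nu_k$ are locally bounded. By \er{v}, the truncations $v_k$ are locally bounded in $BV$, and $u_k-v_k\to0$ in $L^2_{loc}(\Omega)$. Along a subsequence, $u_k\to u\in BV_{loc}(\Omega,\{-1,1\})$ in $L^1_{loc}$, and
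\[
\frac{E_k}{L_k}\rightharpoonup\mu,\qquad\frac1{L_k}\nabla U_k\otimes\nabla U_k\,dy\rightharpoonup S\mu .
\]
Here $S$ is symmetric and nonnegative. Its trace is $2$, because $\nu_k/L_k\rightharpoonup0$.

Let $\Sigma=\supp\mu$. By Lemma \ref{point}, every point of $\Sigma$ is a limit of points of the transition sets $Z_k$. In particular $\Sigma\subset\Omega$. Conversely, by Lemma \ref{eta}, every accumulation point of the sets $Z_k$ in $\Omega$ belongs to $\Sigma$. Lemma \ref{point} then gives $u_k\to u$ locally uniformly in $\Omega\setminus\Sigma$, and so $J_u\subset\Sigma$. By Lemma \ref{eta} and \er{mono},
\begin{equation}\label{dens}
c\,r^{N-1}\leq\mu(B_r(x))\leq C'r^{N-1}
\end{equation}
for $x\in\Sigma$ and small $r$, with $C'$ locally uniform in $x$.

Passing to the limit in \er{stat} gives $\int(I_{N+1}-S):DX\,d\mu=0$. The choice $X=t\zeta e_{N+1}$, with $\zeta$ arbitrary, shows that $S_{N+1,N+1}=1$. The upper left $N\times N$ block $S'$ of $S$ therefore has trace one. Thus $A:=I_N-S'$ satisfies
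\[
0\leq A\leq I_N,\qquad\operatorname{tr}A=N-1,\qquad\int A:D\xi\,d\mu=0\quad\text{for all }\xi\in C_c^1(\Omega,\R^N).
\]

Let $x$ be a $\mu$-Lebesgue point of $A$, and let $\bar\mu$ be a limit of $r^{1-N}\mu(x+r\,\cdot)$ along a sequence $r\to0$. Then $A(x)\nabla\bar\mu=0$. If $A(x)$ were invertible, $\bar\mu$ would be a multiple of $\mathcal L^N$, which contradicts the lower bound in \er{dens}. So $A(x)$ has a zero eigenvalue, and its other eigenvalues must equal one. Hence $A(x)$ is the orthogonal projection onto a hyperplane.

The pair $(\mu,A)$ is therefore a stationary varifold of positive density. By Theorem \ref{allard} and \er{dens}, $\Sigma$ is countably rectifiable, $\mu=\frac2\pi\theta\,\HH\llcorner\Sigma$ with $\theta>0$, and $A$ is a.e.\ the projection onto the tangent plane. This proves (ii).

It remains to determine $\theta$. At $\HH$-a.e.\ $x\in\Sigma$ the following hold:
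\begin{itemize}
\item $r^{1-N}\mu(x+r\,\cdot)\rightharpoonup\frac2\pi\theta(x)\HH\llcorner T$ as $r\to0$, for a hyperplane $T\subset\R^N$;
\item $x$ is a $\mu$-Lebesgue point of $S$, and $S'(x)$ vanishes on $T$;
\item $u$ is approximately continuous at $x$, or $x\in J_u$ with normal orthogonal to $T$ (Theorem \ref{BV}).
\end{itemize}
Rotate so that $T=\{x_N=0\}$, and take $r_j\to0$. Choose $k(j)\to\infty$ so fast that $\ln(r_j/\e_{k(j)})/L_{k(j)}\to1$ and that the functions $U_{k(j)}(x+r_j\,\cdot)$ inherit these three limits. These functions satisfy the hypotheses of Proposition \ref{flat} with $\theta=\theta(x)$, and $u^+\neq u^-$ exactly when $x\in J_u$. Hence $\theta(x)$ is an integer with the stated parity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $U_k$ be the Poisson integral of $u_k$, and let $O=\Omega\times\R$. Since $u_k$ is bounded and belongs to $H^{1/2}_{loc}(\Omega)$, the function $U_k$ is locally in $H^1$ up to $\Omega$ and is a weak solution of \er{BR}. By Theorem \ref{reg}(a) it is a solution in $O$, and $-\partial_tU_k=(-\Delta)^{1/2}u_k$ on $\Omega$.

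Let $\zeta\in C_c^\infty(O)$ and $\zeta_0=\zeta(\cdot,0)$. Green's formula for $U_k^2$ and the bound $|U_k|\leq1$ give
\[
\int\zeta|\nabla U_k|^2dy=\int_\Omega\zeta_0\,u_k(-\Delta)^{1/2}u_k\,dx+O_\zeta(1).
\]
In $\Omega$ we also have
\[
2u_k(-\Delta)^{1/2}u_k=(-\Delta)^{1/2}(u_k^2)+\gamma_N\int_{\R^N}\frac{|u_k(x)-u_k(x')|^2}{|x-x'|^{N+1}}dx' .
\]
After integration against $\zeta_0$, the first term on the right is $O_\zeta(1)$, because $(-\Delta)^{1/2}\zeta_0\in L^1(\R^N)$. The contribution of $x'\notin\Omega$ to the second term is also $O_\zeta(1)$. Consequently
\[
\int\zeta\,dE_k=|\ln\e_k|\int\zeta_0\,d\mu_k+O_\zeta(1).
\]
Thus Theorem \ref{mainBR} applies and gives (i)--(iii).

Let $\mu$ be the limit in (i). The upper limit of $\frac{\gamma_N}{4|\ln\e_k|}\|u_k\|^2_{H^{1/2}(\Omega')}$ is at most $\mu(\overline{\Omega'})=\mu(\Omega')$. If $\Omega''\Subset\Omega'$ is open, then the interaction between $\Omega''$ and $\Omega\setminus\Omega'$ stays bounded, and so does $\nu_k(\Omega'')$. So the lower limit is at least $\mu(\Omega'')$. Exhausting $\Omega'$ and using $\gamma_ND_N=1/\pi$, we obtain \er{formula}.
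\end{proof}

\section{Appendix: Known results on boundary regularity, varifolds and $BV$ functions}

Part (a) of the first theorem is \cite[Lemma 2.3]{CSM}. Part (b) is the standard linear estimate for the Robin problem; see \cite{Lb}.

\begin{theorem}\label{reg}
(a) Let $U\in H^1(B_1^+(0))$, with $|U|\leq1$, be a weak solution of $\Delta U=0$ with $\partial_tU=W'(U)$ on $\{t=0\}$. Then $U\in C^2(\overline{B^+_{1/4}(0)})$, with norm bounded in terms of $N$ and $W$.

(b) Let $h$ be harmonic in $B_1^+(0)$ and of class $C^2$ up to $\{t=0\}$. Suppose that $\partial_th=ah$ on $\{t=0\}$, where $a$ is Lipschitz. Then
\[
\sup_{B_{1/2}^+(0)}|\nabla h|\leq C\sup_{B_1^+(0)}|h|,
\]
where $C$ depends only on $N$ and $\|a\|_{C^{0,1}}$.
\end{theorem}

\begin{theorem}[\cite{Al1}; see also {\cite[Theorem 42.4]{Si}}]\label{allard}
Let $\mu$ be a Radon measure in an open set $\Omega\subset\R^N$, and let $A$ be a measurable field of orthogonal projections onto hyperplanes. Suppose that $\int A:D\xi\,d\mu=0$ for all $\xi\in C_c^1(\Omega,\R^N)$, and that $\liminf_{r\to0}r^{1-N}\mu(B_r(x))>0$ for $\mu$-a.e.\ $x$. Then $\mu$ is an $(N-1)$-rectifiable measure. At $\mu$-a.e.\ $x$, the matrix $A(x)$ is the projection onto its approximate tangent plane.
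\end{theorem}

\begin{theorem}[{\cite[Theorem 3.78]{AFP}}]\label{BV}
Let $u\in BV_{loc}(\Omega)$. Then $\HH$-a.e.\ point of $\Omega$ is either a point of approximate continuity or belongs to the approximate jump set $J_u$. The set $J_u$ is countably $\HH$-rectifiable, and the jump direction is normal to it $\HH$-a.e.
\end{theorem}

The last result is a form of Allard's strong constancy lemma \cite{Al2}. We include its short proof.

\begin{lemma}\label{const}
Let $B\subset\R^d$ be a ball. Let $f_k\geq0$, $T_k$ and $h_k$ be continuous scalar, matrix and vector fields on $B$ such that $\nabla f_k=\Div T_k+h_k$ in the sense of distributions. Suppose that $\|T_k\|_{L^1}+\|h_k\|_{L^1}\to0$, and that $f_k\,dz\rightharpoonup c\,dz$ as Radon measures for a constant $c$. Then $f_k\to c$ in $L^1_{loc}(B)$.
\end{lemma}

\begin{proof}
Let $0\leq\zeta\in C_c^\infty(B)$. Then $\nabla(\zeta f_k)=\Div(\zeta T_k)+\tilde h_k$, where the fields $\tilde h_k$ are bounded in $L^1$ and supported in $\supp\zeta$. Hence
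\[
\zeta f_k=\Delta^{-1}\Div\Div(\zeta T_k)+\Delta^{-1}\Div\tilde h_k .
\]
The first term tends to zero in distributions. It also tends to zero in measure, by the Calder\'on--Zygmund weak type estimate. The second term is precompact in $L^1_{loc}$, so it converges there to $c\zeta$. Thus $f_k\to c$ locally in measure. Since $0\leq(c-f_k)^+\leq c$, we conclude that
\[
\int\zeta|f_k-c|\,dz=\int\zeta(f_k-c)\,dz+2\int\zeta(c-f_k)^+dz\to0 .\qedhere
\]
\end{proof}

\end{document}
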